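\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Diffusion under general time-dependent perturbations]{Global diffusion at the optimal speed in Hamiltonian systems with general time-dependent perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n$ penduli and a $d$-dimensional rotator, coupled by a perturbation of size $\eps$ that has an arbitrary bounded dependence on time. Gidea and de la Llave computed the $O(\eps)$ change of the action along one homoclinic excursion. We show that these changes can be accumulated, in any direction and for an unlimited time.

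Assume that the frequency map of the rotator satisfies a weak non-degeneracy condition of R\"ussmann type. Then, for an open and dense set of perturbations, every curve in action space with speed at most $c\eps/\log(1/\eps)$ is followed by a true orbit, at all times, up to a power of $\eps$. The order of the speed is optimal, and the condition on the rotator cannot be omitted. For an arbitrary rotator we still obtain a drift of order one in time $O(\eps^{-1}\log(1/\eps))$.

Under the twist condition, our hypothesis on the perturbation is also generic among periodic and among quasi-periodic perturbations, smooth or analytic, away from resonances of codimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to pass from one homoclinic excursion to arbitrarily many, in rotator-pendulum systems whose perturbation has \emph{no periodicity or recurrence in time}.

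The main theorem of Gidea and de la Llave \cite{GL} concerns a single excursion. Under two non-degeneracy conditions on the Melnikov potential, called \textbf{H3} and \textbf{H4} there, the excursion changes the action by an amount of order $\eps$, given by a derivative of the potential. They prove that the conditions are generic for periodic perturbations, and they expect that periodicity can be relaxed. They leave aside the question of whether the changes add up.

We answer both questions. A uniform strengthening of \textbf{H3} and \textbf{H4} is open and dense among all bounded time-dependent perturbations. Under this condition and a mild one on the rotator, the action can be made to follow \emph{every} sufficiently slow curve.

\subsection{The model}

\subsubsection{Unperturbed system}
Let $\T=\R/\Z$. We write $x=(p,q)\in\R^n\times\T^n$ for the penduli and $z=(I,\vphi)\in\Lambda=\R^d\times\T^d$ for the rotator. The unperturbed Hamiltonian is
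\[
H_0=h_0(I)+\sum_{i=1}^nP_i,\qquad P_i=\pm\left(\tfrac12p_i^2+V_i(q_i)\right),
\]
with arbitrary signs. We put $\omega=\nabla h_0$ and $R^\sigma(I,\vphi)=(I,\vphi+\sigma\omega(I))$.

\subsubsection{Perturbation}
The perturbed system is
\begin{equation}\label{sys}
(\dot x,\dot z)=J\nabla\big(H_0+\eps h(x,z,t)\big)+\eps^2Y(x,z,t;\eps),
\end{equation}
where $J\nabla f=(-\partial_qf,\partial_pf,-\partial_\vphi f,\partial_If)$. The field $Y$ need not be Hamiltonian. It accounts, in particular, for a smooth dependence of $h$ on $\eps$. We take $\eps>0$; our assumptions are invariant under $h\mapsto-h$.

The \emph{inner flow} $\phi^{t,s}$ is the flow on $\Lambda$, from time $s$ to time $t$, of the Hamiltonian $h_0(I)+\eps h(0,z,t)$.

\subsubsection{Overview of the mechanism}
An excursion displaces $z$ by $O(\eps)$ and takes a time of order $\log(1/\eps)$. During that time the inner flow may move the action much further, and under general time-dependence it need not have any invariant tori. We use three ideas to deal with this.

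First, a feedback rule for choosing the excursions turns them into a control. True orbits can then follow all the $c\eps$-pseudo-orbits of a sequence of symplectic maps. Second, these maps preserve volume, so the set reached by pseudo-orbits grows by an isoperimetric inequality. Third, the inner flow moves the action very little \emph{on average over initial conditions}, whatever the time-dependence. The growth therefore outweighs the loss of volume from a thin tube around the prescribed curve. No resonance has to be analyzed in this argument.

\subsubsection{Relation with Arnold diffusion}
For periodic a priori unstable systems, a conjecture from \cite{AKN}, stated as Conjecture 2 in \cite{DT}, has three parts. Diffusion should occur for an open and dense set of perturbations, along any curve, and with speed of order $\eps/|\log\eps|$. We prove all three for \eqref{sys}, for all $n$ and $d$, in the general, periodic and quasi-periodic classes.

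\subsubsection{Organization of the paper}
Section~\ref{sec:results} lists the assumptions and the results, and compares them with earlier work. Section~\ref{sec:proofs} contains the proofs. Appendix~\ref{app} recalls the invariant manifold theorem that we use.

\section{Set-up and main results}\label{sec:results}

Throughout, $\I\subset\R^d$ is a compact set of actions. Only a neighborhood of $\I$ matters, so we may assume that $h_0$ has compact support. The letters $c,C$ denote positive constants that do not depend on $\eps$ or on time.

\subsection{Assumptions}

\subsubsection{Assumptions \textbf{A1} and \textbf{A2}}
Let $C^r_b$ be the space of functions whose derivatives up to order $r$ are continuous and bounded, with the topology of uniform convergence of these derivatives.

\smallskip
\textbf{A1.} \textit{The functions $h_0,V_i$ are $C^\infty$, and $h\in C^r_b$ with $5\le r\le\infty$. The field $Y(\cdot;\eps)$ is bounded in $C^4_b$, uniformly in $\eps$.}

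\smallskip
\textbf{A2.} \textit{We have $V_i(0)=V_i'(0)=0$ and $V_i''(0)=-\lambda_i^2$ with $\lambda_i>0$. The $i$-th pendulum has an orbit $\gamma_i(\sigma)$ homoclinic to the origin.}

\subsubsection{The Melnikov potential}
Fix $1\le m\le n$. We use excursions in which the first $m$ penduli swing and the others rest. Put $\gamma(\tau)=(\gamma_1(\tau_1),\dots,\gamma_m(\tau_m),0,\dots,0)$ and $\bar1=(1,\dots,1)\in\R^m$. Define
\[
\M(\tau,z,t)=\int_{-\infty}^{\infty}\big[h(\gamma(\sigma\bar1-\tau),R^\sigma z,t+\sigma)-h(0,R^\sigma z,t+\sigma)\big]\,d\sigma .
\]
For $m=n$ this is the potential of \cite{GL}, up to the signs of $\M$ and $\tau$. A non-degenerate critical point in $\tau$ gives an excursion that displaces $z$ by $\eps J\nabla_z\M$, to first order. For $\rho>0$ let
\[
\K_\rho(z,t)=\{0\}\cup\big\{\nabla_z\M(\tau,z,t):\ \nabla_\tau\M=0,\ |\tau|\le\rho^{-1},\ \|(D_\tau^2\M)^{-1}\|\le\rho^{-1}\big\}.
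\]
The vector $0$ stands for making no excursion.

\subsubsection{Assumptions \textbf{A3} and \textbf{A4}}\mbox{}

\smallskip
\textbf{A3.} \textit{There are $\rho>0$ and functions $G_t$ on $\Lambda$, $t\in\R$, with $\|G_t\|_{C^2}\le\rho^{-1}$ and the following property. For all $z\in\I\times\T^d$, all $t\in\R$ and all unit vectors $e\in\R^{2d}$, some $\xi\in\K_\rho(z,t)$ satisfies $\langle\xi-\nabla G_t(z),e\rangle\ge\rho$.}

\smallskip
Thus the convex hull of the available displacements contains a ball whose center is a Hamiltonian vector field. In particular, at every $(z,t)$ some non-degenerate critical point has $\partial_\vphi\M\ne0$. For $m=n$, it follows that \textbf{H3} and \textbf{H4} of \cite{GL} hold near every point.

\smallskip
\textbf{A4.} \textit{There is $l\ge1$ such that, at each $I\in\I$, the partial derivatives of $\omega$ of orders $1,\dots,l$ span $\R^d$.}

\smallskip
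The case $l=1$ is the twist condition $\det D\omega\neq0$. If $h_0$ is analytic on a connected neighborhood of $\I$, then \textbf{A4} says that the image of $\omega$ lies in no affine hyperplane.

\subsection{Main results}

Put
\[
\lambda=\tfrac13\min_i\lambda_i,\qquad T=40\lambda^{-1}\log(1/\eps),\qquad t_j=t_0+2jT,
\]
where $t_0\in\R$ is arbitrary. Let $\psi_j$ be the time-$\eps$ map of the Hamiltonian $G_{t_j}$, and let $f_j=\phi^{t_{j+1},t_j}\circ\psi_j$. The maps $f_j$ are symplectic.

\begin{thm}\label{shadow}
Assume \textbf{A1}--\textbf{A3}. There are a compact neighborhood $\I_1$ of $\I$ and constants $c_0,C,\eps_0>0$ such that the following holds for $0<\eps<\eps_0$. Let $\bar z_0,\dots,\bar z_N\in\I_1\times\T^d$, with $N$ arbitrary, satisfy
\begin{equation}\label{pseudo}
\dist(\bar z_{j+1},f_j(\bar z_j))\le c_0\eps .
\end{equation}
Then \eqref{sys} has a solution with $\dist(z(t_j),\bar z_j)\le C\eps T^2$ for all $j$, and $|p(t)|\le C$ on $[t_0,t_N]$.
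\end{thm}

Our main result is the following.

\begin{thm}\label{main}
Assume \textbf{A1}--\textbf{A3}.

\textup{(a)} Let $0<\delta<1/2$, and let $\eps$ be sufficiently small. For all $z_0\in\I\times\T^d$ and $t_0\in\R$, there is a solution of \eqref{sys} with $\dist(z(t_0),z_0)\le\delta$ whose action leaves $\I$ within time $C\log(1/\delta)\,\eps^{-1}\log(1/\eps)$.

\textup{(b)} Assume also \textbf{A4}. There are $c,\eps_0>0$ such that the following holds for $0<\eps<\eps_0$. For every interval $\mathcal J\subseteq\R$, bounded or not, and every curve $\chi:\mathcal J\to\I$ with Lipschitz constant at most $c\eps/\log(1/\eps)$, there is a solution of \eqref{sys} with
\[
|I(t)-\chi(t)|\le\eps^{1/(15l)}\qquad\text{for all }t\in\mathcal J .
\]
\end{thm}

Part (a) requires no non-degeneracy of $h_0$. Part (b) does require some.

\begin{prop}\label{counter}
Suppose that $k\cdot\omega$ is constant on a ball $B$, for some $k\in\Z^d\setminus\{0\}$. Then, for a non-empty open set of $h\in C^r_b$ and all small $\eps$, no solution follows a constant curve in the interior of $B$, in the sense of Theorem~\ref{main}\textup{(b)}, for a time $2/\eps$.
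\end{prop}

Next we state that \textbf{A3} is generic.

\begin{thm}\label{gen1}
For all $h_0$, $\I$, $m$ and $5\le r\le\infty$, the perturbations satisfying \textbf{A3} form an open and dense subset of $C^r_b$.
\end{thm}

Periodic and quasi-periodic perturbations are nowhere dense in $C^r_b$, so they need their own statement. Fix $\nu\in\R^b$ with rationally independent components; $b=1$ is the periodic case. Consider $h=\hat h(x,z,\nu t)$, where $\hat h$ is $\Z^b$-periodic in its last argument. Let $\mathcal X$ be the space of such $\hat h$ of class $C^r_b$, $5\le r\le\infty$, or the space of those that are real analytic and bounded on a fixed complex strip.

\begin{thm}\label{gen2}
Let $m=1$ and $\det D\omega\ne0$ on $\I$. For each $\hat h$ in an open and dense subset of $\mathcal X$, there is a finite union $E$ of resonant submanifolds of codimension at least $b+1$ such that \textbf{A3} holds on every compact subset of $\I\setminus E$. If $d\le b$, then $E$ is empty.
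\end{thm}

Almost every small translate of a smooth curve in the interior of $\I$ misses $E$. So, in these classes too, every such curve is followed with any given accuracy, at a speed of order $\eps/\log(1/\eps)$.

\begin{rem}
The order of the speed cannot be increased. Take one standard pendulum, $h_0=|I|^2/2$, $Y=0$, and let $h$ be a trigonometric polynomial in $(\vphi,t)$ with analytic coefficients. Berti, Biasco and Bolle \cite{BBB} prove that for each $\kappa>0$ there is $\kappa_0>0$ such that, for small $\eps$, solutions starting in a given bounded set satisfy $|I(t)-I(0)|\le\kappa$ for $|t|\le\kappa_0\eps^{-1}\log(1/\eps)$. By Theorem~\ref{gen2} and the openness of \textbf{A3}, some of these $h$ satisfy \textbf{A3} on a ball.
\end{rem}

\begin{rem}
For analytic $h_0$ and $d=1$, Theorem~\ref{main}(b) and Proposition~\ref{counter} cover all cases. For analytic $h_0$ and $d\ge2$, they leave open the case where the image of $\omega$ lies in an affine hyperplane but in none with a rational normal. We also do not know whether the twist condition in Theorem~\ref{gen2} can be replaced by \textbf{A4}.
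\end{rem}

\subsection{Comparison with related works}

The first-order description of an excursion is the theory of the scattering map \cite{DLS08}. For general time-dependence it is developed in \cite{GL,GLM}.

The closest quantitative results are those of Treschev \cite{T04,T12} and Davletshin and Treschev \cite{DT}, which follow \cite{BBB}. They prove the conjecture above for one pendulum, periodic perturbations and a twist rotator. For $d\ge2$, \cite{DT} requires more than $d+3$ derivatives and follows curves of finite length. Their unperturbed Hamiltonian may couple the action to the energy of the pendulum, which ours does not. We allow any number of penduli, quasi-periodic or arbitrary time-dependence, and unbounded time intervals. In the general class we also allow rotators without twist.

Periodic perturbations of several penduli are treated, without time estimates, in \cite{DLS16,GLS,CL}. The first of these follows paths when the perturbation is a trigonometric polynomial in the angles. The other two give a drift whose size depends on the perturbation. A drift of prescribed size for $n=d=1$, again without time estimates, is obtained in \cite{DZ}.

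Several of our tools come from elsewhere.
\begin{itemize}
\item Scattering maps are used as controls in \cite{GLS2,Par}. Theorem~\ref{shadow} plays the role that blenders play in \cite{NP,Par}. Its feedback rule is a form of second-order sigma-delta quantization; see \cite{DD}.
\item The growth in volume of reachable sets is a method from the control of incompressible flows \cite{NN,BIN}. Preservation of area is used to produce drift in \cite{GT}.
\item The proof of Lemma~\ref{avg} is Gallagher's argument for the large sieve.
\item Parametric transversality is used for analytic perturbations in \cite{CL}.
\end{itemize}

\section{Proofs of the results}\label{sec:proofs}

\subsection{Properties of the Melnikov potential}

For $e=(e_I,e_\vphi)\in\R^{2d}$ put $e(\sigma)=DR^\sigma(z)e=(e_I,e_\vphi+\sigma D\omega(I)e_I)$. Then $|e(\sigma)|\le C(1+|\sigma-\tau_i|)|e(\tau_i)|$.

Each derivative of order at most $4$ of the integrand of $\M$ contains a factor $O(\sum_ie^{-\lambda_i|\sigma-\tau_i|})$. Hence $\M$ is $C^4$, and for $i+j\le4$,
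\begin{equation}\label{Mbounds}
|D_\tau^iD_z^j\M|\le C(1+|\tau|)^j,\qquad
|\partial_e\M|+|\nabla_\tau\partial_e\M|\le C\sum_{i=1}^m|e(\tau_i)| .
\end{equation}
Here $C$ is proportional to $\|h\|_{C^5}$. By the implicit function theorem, the critical points in the definition of $\K_\rho$ persist, uniformly, under small changes of $z$ and $h$. So \emph{\textbf{A3} is open in $h$, and it holds on a neighborhood of $\I$}, with a smaller $\rho$.

A change of variable gives
\begin{equation}\label{cov}
\M(\tau+s\bar1,z,t)=\M(\tau,R^sz,t+s).
\end{equation}
It is therefore enough to check \textbf{A3} for $t$ in an arithmetic progression. For the other times we take $G_t=G_{t+s}\circ R^s$ with $s$ bounded.

Finally, we can prescribe changes of $\M$. For $i\le m$, choose smooth compactly supported functions $\beta_i,\sigma_i$ of $x_i=(p_i,q_i)$. We ask that $\beta_i$ be supported near $\gamma_i(0)$, that $\int\beta_i(\gamma_i(\sigma))\,d\sigma=1$, and that $\sigma_i(\gamma_i(\sigma))=\sigma$ on the support of $\beta_i\circ\gamma_i$. For any smooth bounded function $F$ on $\Lambda\times\R$,
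\begin{equation}\label{inverse}
\beta_i(x_i)\,F(R^{-\sigma_i(x_i)}z,\,t-\sigma_i(x_i))\quad\text{has potential}\quad F(R^{\tau_i}z,\,t+\tau_i).
\end{equation}
This construction is bounded in each $C^r_b$ and preserves quasi-periodicity.

\subsection{Proof of Theorem \ref{shadow}}

We use the coordinates $(u,v,z)$ of Appendix~\ref{app}, in a box $|u|,|v|<r_0$. For $\eps=0$, $u_i$ and $v_i$ are unstable and stable coordinates of the $i$-th pendulum. The equations are
\begin{equation}\label{box}
\dot u=A^+u,\qquad\dot v=A^-v,\qquad\dot z=(0,\omega(I))+\eps Z .
\end{equation}
Here $A^\pm$ and $Z$ are bounded in $C^1$ as functions of $(u,v,z)$, and $A^\pm=\pm\operatorname{diag}(\lambda_i)+O(r_0+\eps)$.

An \emph{admissible disc} at a given time is a $C^1$ graph $u\mapsto(v(u),z(u))$ over $|u|<r_0$ such that
\[
|v|,\ |Dv|\le\eps^2,\qquad|Dz|\le\eps^{1/2}.
\]
Its \emph{center} is $z(0)$.

\subsubsection{Passage through the box}

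\begin{lem}\label{passage}
Consider a $C^1$ graph over $|u|<\eps^2$ with $|v|<r_0$ and $|Dv|,|Dz|\le\eps^{-2}$. Let $T/2\le T'\le T$. A part of this graph, contained in $|u|\le\eps^{20}$ and containing $u=0$, stays in the box for time $T'$ and is carried onto an admissible disc.
\end{lem}

\begin{proof}
An orbit that stays in the box for time $T'$ has $|u(\sigma)|\le r_0e^{-\lambda(T'-\sigma)}$ and $|v(\sigma)|\le r_0e^{-\lambda\sigma}$. Also $e^{-\lambda T'}\le\eps^{20}$.

Give $\delta\vphi$ a small fixed weight in the norm of $\delta z$, and then take $r_0$ small. The variational equations give
\begin{align*}
|\delta u|'&\ge\lambda|\delta u|-C|u|(|\delta v|+|\delta z|),\\
|\delta v|'&\le-\lambda|\delta v|+C|v|(|\delta u|+|\delta z|),\\
|\delta z|'&\le\tfrac\lambda4|\delta z|+C\eps(|\delta u|+|\delta v|).
\end{align*}
For a vector tangent to the graph let $y=(|\delta v|+|\delta z|)/|\delta u|$. Then
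\[
y'\le-\tfrac\lambda2y+C(|v|+\eps)+C|u|y^2 .
\]
As long as $C|u|y\le\lambda/4$, we obtain $y\le C\eps^{-2}e^{-\lambda\sigma/4}+C\eps$. This implies $|u|y\le C\eps^{-2}e^{-\lambda T'/4}+C\eps\le C\eps$. So the bound persists up to $T'$, and $y(T')\le C\eps$.

The ratio $y_1=|\delta v|/|\delta u|$ satisfies $y_1'\le-\lambda y_1+C\eps^{-2}e^{-\lambda\sigma}$. Hence $y_1(T')\le\eps^2$.

Consider the map $u(0)\mapsto u(T')$ on the open set of points of the graph that stay in the box. It is a local diffeomorphism by the bounds above. It is proper as a map to $\{|u|<r_0\}$, because $|u|$ increases and $|v|$ decreases along orbits. So it is a covering of this ball, and the component of $0$ is mapped diffeomorphically.
\end{proof}

\subsubsection{One excursion}

\begin{lem}\label{step}
Consider an admissible disc at time $t-T$ with center $z^-$. Put $z_*=\phi^{t,t-T}(z^-)$ and let $\xi\in\K_\rho(z_*,t)$. A part of the disc is carried by \eqref{sys} onto an admissible disc at time $t+T$, with center
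\[
\phi^{t+T,t}(z_*+\eps J\xi)+O(\eps^{4/3}).
\]
The orbits of this part have $|p|\le C$ and $z(t)=z_*+O(\eps T^2)$.
\end{lem}

\begin{proof}
If $\xi=0$, apply Lemma~\ref{passage} twice. Along the orbit with $u=0$ we have $x=O(\eps)$, so its $z$-component follows the inner flow up to $O(\eps^2T^2)$.

Now let $\xi=\nabla_z\M(\tau_*,z_*,t)$. Fix $\ell$, depending only on $\rho$, such that $\gamma(\sigma\bar1-\tau)$ lies in the box of half the size whenever $|\sigma|\ge\ell$ and $|\tau|\le\rho^{-1}+1$. Lemma~\ref{passage} gives an admissible disc at time $t-\ell$. On this disc $z=R^{-\ell}z_*+O_{C^1}(\eps^{1/2})$.

\emph{Step 1: the splitting.} Parametrize $u$ by $(\tau,u')$. The first $m$ components of $u$ are the unperturbed coordinates of $\gamma(-\ell\bar1-\tau)$, and $u'$ denotes the other components, which are small. Let $\Theta(\tau,u',z;\eps)$ be the $u$-coordinate at time $t+\ell$ of the orbit that starts at $(u,0,z)$ at time $t-\ell$. This function is bounded in $C^3$.

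For $\eps=0$ the components $\Theta_i$ with $i\le m$ vanish. The other components depend only on $u'$, and they define a local diffeomorphism fixing $0$. Thus $\Theta_i=\eps a_i(\tau,u',z)+O_{C^1}(\eps^2)$ for $i\le m$.

We identify $a_i$ at $u'=0$ by the usual Melnikov computation. The orbit has $v=0$ in the past, so $|x(t+\sigma)|\le C(e^{-\lambda|\sigma|}+\eps)$ for $\sigma\le\ell$. Also $P_i=O(|x|^2)$ and $\dot P_i=\eps\nabla P_i\cdot J\nabla_{x_i}h+O(\eps^2|x|)$. Along the unperturbed orbit,
\[
\nabla P_i\cdot J\nabla_{x_i}h=\partial_{\tau_i}\big[h(\gamma(\sigma\bar1-\tau),R^{\sigma+\ell}z,t+\sigma)\big].
\]
Integrate from $\sigma=-T$ and use dominated convergence. At time $t+\ell$, the quantity $P_i/\eps$ tends to the integral of this expression over $(-\infty,\ell)$.

Now take the point at time $t+\ell$ with the same $(v,z)$ and with $u=0$. By the same argument in forward time, its $P_i/\eps$ tends to minus the integral over $(\ell,\infty)$. Subtracting,
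\[
\partial_{u_i}P_i(\gamma_i(\ell-\tau_i))\;a_i(\tau,0,z)=\partial_{\tau_i}\M(\tau,R^\ell z,t).
\]
The first factor is bounded away from zero.

\emph{Step 2: the new disc.} Let $\tilde u(\tau,u')$ be the $u$-coordinate at time $t+\ell$ of the points of our disc. By Step 1, the map
\[
(\tau,u')\mapsto(\tilde u_1/\eps,\dots,\tilde u_m/\eps,\tilde u_{m+1},\dots,\tilde u_n)
\]
is $O(\eps^{1/2})$-close in $C^1$ to a $C^2$-bounded map that vanishes at $(\tau_*,0)$. The derivative of the latter map at that point is block triangular, with a uniformly bounded inverse.

Hence a piece of the disc, within $O(\eps^{1/2})$ of $(\tau_*,0)$, is carried onto a graph over $|u|<\eps^2$ with slopes $O(1/\eps)$. Lemma~\ref{passage} then gives an admissible disc at time $t+T$.

\emph{Step 3: the new center.} Consider the orbit that ends at $u=0$. It has $z(t-T)=z^-+O(\eps^{20})$, and
\[
x(t+\sigma)=\gamma(\sigma\bar1-\tau_*)+O(\eps^{1/2}),\qquad|\sigma|\le T .
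\]
For $|\sigma|\le\ell$ this follows from Step 2. For $\sigma<-\ell$ we have $|v|\le\eps^2$, and $u$ solves an $O(\eps)$-perturbation of an equation that contracts in backward time. For $\sigma>\ell$ we have $u=0$, and we argue in the same way with $v$ in forward time.

Since $R^\sigma$ is symplectic, $w(\sigma)=R^{-\sigma}z(t+\sigma)$ satisfies $w=z_*+O(\eps T^2)$ and
\[
w'(\sigma)=\eps J\nabla_z\big[h(x(t+\sigma),R^\sigma z,t+\sigma)\big]_{z=z_*}+O(\eps^2T^4).
\]
The same equation, with $x=0$, holds for the inner orbit of $z_*$ on $[-T,0]$ and for the inner orbit of $z_*+\eps J\xi$ on $[0,T]$. Integrating and subtracting, the values of $w(T)$ for the true orbit and for this broken inner orbit differ by
\[
\eps J\nabla_z\M(\tau_*,z_*,t)-\eps J\xi+O(\eps^{3/2}T^2)=O(\eps^{3/2}T^2).
\]
Applying $R^T$ gives the formula for the center.

For the last assertion, all the selected orbits start with $z=z^-+O(\eps^{20})$, and the equation for $z$ differs from the inner one by $O(\eps)$.
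\end{proof}

\subsubsection{The feedback rule}

Choose $\I_1$ and $\rho$ so that \textbf{A3} holds on a neighborhood of $\I_1$. Start at time $t_0-T$ with the disc $v=0$, $z=\phi^{t_0-T,t_0}(\bar z_0)$, and apply Lemma~\ref{step} at the times $t_j$. Its points $z_*$ form a sequence with $z_0=\bar z_0$ and
\[
z_{j+1}=\phi^{t_{j+1},t_j}(z_j+\eps J\xi_j)+O(\eps^{5/4}).
\]
We may choose $\xi_j\in\K_\rho(z_j,t_j)$ after $z_j$ is known. It suffices to keep $z_j-\bar z_j=O(\eps T)$, since any orbit through the last disc then proves the theorem.

Put $A_j=D\omega(\bar I_j)$ and $\zeta_j=J(\xi_j-\nabla G_{t_j}(z_j))$. Then $|\zeta_j|\le C_1$ for some constant $C_1$. Within $O(\eps T)$ of $\bar z_j$, the derivative of $\phi^{t_{j+1},t_j}$ is
\[
(a,a')\mapsto(a,\,a'+2TA_ja),\quad\text{up to }O(\eps T^3).
\]
To absorb this shear, define $w_j$ by $w_0=0$ and $w_{j+1}=w_j+a_j+\zeta_j^I$, where $\zeta_j^I$ is the action component and
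\[
z_j-\bar z_j=\eps\,(a_j,\ a_j'+2TA_jw_j).
\]
We have $A_{j+1}-A_j=O(\eps T)$. So, while $a_j,a_j',w_j$ stay below a fixed bound and $\eps$ is small, \eqref{pseudo} gives
\[
(a_{j+1},a'_{j+1})=(a_j,a_j')+\zeta_j+d_j,\qquad|d_j|\le2c_0 .
\]

Set
\[
c_0=\rho/8,\quad C_2=C_1+\rho,\quad C_3=C_2^2/\rho+C_2,\quad\mu=\frac{\rho}{8(C_3+C_1)}<1,
\]
and $X_j=(a_j+\mu w_j,\,a_j')$. Using \textbf{A3}, choose $\xi_j$ so that $\langle\zeta_j,X_j\rangle\le-\rho|X_j|$. We claim that
\[
|X_j|\le C_3,\qquad\mu|w_j|\le C_3+C_1\qquad\text{for all }j .
\]
Suppose this holds for $j$. Then $\mu|a_j+\zeta_j^I|\le\rho/4$, so $|X_{j+1}-X_j-\zeta_j|\le\rho/2$. It follows that
\[
|X_{j+1}|^2\le|X_j|^2-\rho|X_j|+C_2^2,\qquad|X_{j+1}|\le|X_j|+C_2 .
\]
The first inequality gives $|X_{j+1}|\le C_3$ when $|X_j|\ge C_2^2/\rho$, and the second gives it otherwise. The bound on $w_{j+1}$ follows from $w_{j+1}=(1-\mu)w_j+X_j^I+\zeta_j^I$. This proves the claim and the theorem. \qed

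\subsection{Proof of Theorem \ref{main}}

We write $|A|$ for the volume of a set $A$, and $A^\varrho$ for its open $\varrho$-neighborhood. In the constructions below $\varrho=c_0\eps/2$.

\subsubsection{Proof of part (a)}
Let $A_0\subset\I_1\times\T^d$ be a ball about $z_0$ of radius $c\delta\le\delta/2$, and let $A_{j+1}=f_j(A_j)^\varrho$. Every point of $A_j$ is the end of a sequence satisfying \eqref{pseudo}.

Suppose that $A_j\subset\I_1\times\T^d$. The slices $\{\vphi=\text{const}\}$ of $f_j(A_j)$ have bounded volume. The Brunn--Minkowski inequality, applied in each slice, gives
\[
|A_{j+1}|\ge(1+c\eps)|f_j(A_j)|=(1+c\eps)|A_j| .
\]
So the inclusion fails for a first index $j\le C\eps^{-1}\log(1/\delta)$. We obtain a sequence in $\I_1\times\T^d$, satisfying \eqref{pseudo}, whose last action is within $C\eps T$ of the complement of $\I_1$. Theorem~\ref{shadow} completes the proof.

\subsubsection{Preliminary lemmas}

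\begin{lem}\label{iso}
Let $Q=B\times\T^d$, where $B$ is a ball of radius at most $1$. Let $A\subset Q$ be open, with $\frac14\le|A|/|Q|\le\frac34$. For $0<\varrho\le1$ we have $|(Q\cap A^\varrho)\setminus A|\ge c\varrho|Q|$.
\end{lem}

\begin{proof}
Identify $Q$ with the convex set $B\times[0,1)^d$. Choose two independent uniform points in it, and divide the segment between them into $N=\lceil C/\varrho\rceil$ equal parts, each shorter than $\varrho$. With probability at least $3/16$, the first point is in $A$ and the second is not. In that case some division point lies in $A^\varrho\setminus A$. Each division point has density at most $4^d/|Q|$. Hence $3/16\le4^dN|(Q\cap A^\varrho)\setminus A|/|Q|$.
\end{proof}

\begin{lem}\label{avg}
Assume \textbf{A4}. Let $K(z,s)$ be measurable in $s$ and bounded in $C^2$ with respect to $z$. Let $S$ be large, and let $B$ be a small ball centered in $\I$, of radius at least $S^{-1/(3l)}$. Then the mean over $z\in B\times\T^d$ of
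\[
\Big|\frac1S\int_0^S\partial_\vphi K(R^sz,s)\,ds\Big|
\]
is at most $CS^{-1/(3l)}$.
\end{lem}

\begin{proof}
It suffices to prove this for a cube $B'$ of side $\eta=S^{-1/(3l)}$. By \textbf{A4} and compactness, for each unit vector $a$ some directional derivative of $a\cdot\omega$, of order between $1$ and $l$, has modulus at least $c$ throughout $B'$. If $|f^{(j)}|\ge c$ on an interval, the preimage under $f$ of an interval $L$ has measure at most $C|L|^{1/j}$. By Fubini's theorem, for $k\in\Z^d\setminus\{0\}$ and any interval $L$ of length $1/S$,
\begin{equation}\label{sub}
|\{I\in B':k\cdot\omega(I)\in L\}|\le C\eta^{d-1}S^{-1/l}=C\eta^2|B'| .
\end{equation}

Freeze the action argument of $\partial_\vphi K$ at a point $I_0\in B'$. This costs $O(\eta)$. Write
\[
\partial_\vphi K(I_0,\vphi,s)=\sum_{k\ne0}c_k(s)e^{2\pi ik\cdot\vphi},\qquad
g_k(y)=\frac1S\int_0^Sc_k(s)e^{2\pi iys}\,ds .
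\]
Partition $\R$ into intervals $L$ of length $1/S$. By Plancherel's theorem,
\[
\sum_L\sup_L|g_k|^2\le S\|g_k\|_2^2+2\|g_k\|_2\|g_k'\|_2\le\frac CS\int_0^S|c_k|^2 .
\]
The sum of the right-hand side over $k$ is bounded. By \eqref{sub}, the mean of $\sum_k|g_k(k\cdot\omega(I))|^2$ over $B'$ is at most $C\eta^2$. By Parseval's identity in $\vphi$, this is the mean square of the frozen average.
\end{proof}

\subsubsection{Proof of part (b)}
Extend $\chi$ to $\R$ with the same Lipschitz constant. Choose $c$ so that $|\chi(t_{j+1})-\chi(t_j)|\le c_0\eps/2$. Define
\[
\tilde f_j=f_j+(\chi(t_{j+1})-\chi(t_j),0),\qquad\Psi_j=\tilde f_{j-1}\circ\dots\circ\tilde f_0 .
\]
These maps preserve volume. Put
\[
\theta=\eps^{1/(14l)},\quad\delta=\theta T^2,\quad N=\lfloor\delta/(\eps T)\rfloor,\quad Q_j=\{|I-\chi(t_j)|<\delta\}\times\T^d .
\]
All the sets $Q_j$ have the same volume $|Q|$. Along $N$ steps of any sequence satisfying \eqref{pseudo}, the quantity $I-\chi$ changes by at most $C\delta$.

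\emph{Step 1: little volume leaves the tube.} Let $\widetilde Q=\bigcup_{j\le N}\Psi_j^{-1}Q_j$ and $W=\widetilde Q\setminus\bigcap_{j\le N}\Psi_j^{-1}Q_j$. We claim that
\begin{equation}\label{loss}
|W|\le C\theta|Q| .
\end{equation}
Group the steps into runs of duration $S\asymp\eps^{-3/7}$. During a run that starts at $(z,t)$, the orbit of the maps $\tilde f_j$ stays within $C\eps S^2$ of $R^sz$. So $I-\chi$ changes by
\[
-\eps\int_0^S\partial_\vphi K(R^sz,t+s)\,ds+O(\eps^2S^3),
\]
where
\[
K(z,s)=h(0,z,s)+\sum_j\mathbf 1_{[t_j,t_j+1]}(s)\,G_{t_j}(R^{t_j-s}z).
\]
Both $S^{-1/(3l)}$ and $\eps S^2$ are $O(\theta^2)$. By Lemma~\ref{avg} and the preservation of volume, the modulus of this change has integral at most $C\eps S\theta^2|Q|$ over the orbits starting in $\widetilde Q$.

Let $\Delta(z)$ be the largest change of $I-\chi$ along the first $N$ steps of the orbit of $z$. There are at most $C\delta/(\eps S)$ runs, and an incomplete run contributes at most $C\eps S$. Therefore
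\[
\int_{\widetilde Q}\Delta\le C(\delta\theta^2+\eps S)|Q|\le C\delta\theta^2|Q| .
\]
A point of $W$ either has $\Delta\ge\theta\delta$, or lies within $\theta\delta$ of the boundary of $Q_0$. Each of these sets has volume at most $C\theta|Q|$. This proves \eqref{loss}.

\emph{Step 2: the control restores the loss.} Let $A_0\subset Q_0$ be open with $|A_0|\ge|Q|/2$, and let $A_{j+1}=\tilde f_j(A_j)^\varrho$. We claim that $|A_N\cap Q_N|\ge|Q|/2$.

Suppose not. The sets $\widetilde A_j=\Psi_j^{-1}A_j$ increase with $j$, and
\begin{equation}\label{gain}
|Q|/2\le|\widetilde A_0\cap\widetilde Q|\le|\widetilde A_N\cap\widetilde Q|<|Q|/2+|W| .
\end{equation}
So for each $j<N$ the volume of $\tilde f_j(A_j)\cap Q_{j+1}$ is within $|W|$ of $|Q|/2$. Lemma~\ref{iso} gives
\[
|(\widetilde A_{j+1}\setminus\widetilde A_j)\cap\widetilde Q|\ge c\eps|Q| .
\]
Summing over $j$ and using \eqref{gain}, we get $|W|\ge c\eps N|Q|\ge c\theta T|Q|$. For small $\eps$ this contradicts \eqref{loss}.

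\emph{Step 3: conclusion.} Start with $A_0=Q_0$. After $N$ steps, repeat the construction from $A_N\cap Q_N$, and so on. The sets never become empty. So there are arbitrarily long sequences satisfying \eqref{pseudo} with $|\bar I_j-\chi(t_j)|\le C\delta$.

By Theorem~\ref{shadow} and the bound $\dot I=O(\eps)$, every bounded time interval carries a solution with $|I-\chi|\le C\delta\le\eps^{1/(15l)}$ and $|p|\le C$. A limit of such solutions has the same properties on all of $\R$. \qed

\subsection{Proof of Proposition \ref{counter}}
Let $k\cdot\omega=a$ on $B$, and put $y=k\cdot\vphi-at$. Take $h$ close in $C^1$, for $I\in B$, to
\[
k\cdot I/|k|^2+(2\pi)^{-1}\sin2\pi y .
\]
While $I\in B$, the quantity $\dot y/\eps$ is close to $1$, and $\dot I/\eps$ is close to $-k\cos2\pi y$. Within time $2/\eps$, the variable $y$ crosses a translate of $[-1/4,1/4]$ by an integer. During the crossing, $I$ changes by nearly $-k/\pi$, and so by at least $1/4$ in norm. \qed

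\subsection{Proof of Theorem \ref{gen1}}

We have already shown openness. For density, fix $h$ and a small $\eta>0$, and put $\mu=\eta^6$. We shall obtain \textbf{A3} by a perturbation that is $O(\eta)$ in each $C^r_b$, $r<\infty$. The constants $c,C$ below do not depend on $\eta$.

\subsubsection{Random local perturbations}
Fix a smooth function $\beta$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Fix a smooth compactly supported map $\Xi:\Lambda\to\R^{2d}$ equal to the identity near $0$. For $\bar z$ in a compact neighborhood of $\I\times\T^d$, $\bar s\in[0,1]$ and a unit vector $e'$, consider
\begin{equation}\label{local}
(z,s)\mapsto\eta\,\beta(s-\bar s)\Big[\big\langle e',\Xi(R^{\bar s-s}z-\bar z)\big\rangle-\tfrac12(s-\bar s)^2\Big].
\end{equation}
These functions form a compact family. Let $\mathcal F$ consist of $0$ and a finite $\mu$-net of this family in the $C^3$ norm.

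Choose $F_{i,j}\in\mathcal F$ for $i\le m$ and $j\in\Z$, and put $F_i(z,s)=\sum_jF_{i,j}(z,s-j)$. By \eqref{inverse}, a perturbation of size $O(\eta)$ changes $\M$ into
\[
\M'=\M+\sum_iF_i(R^{\tau_i}z,t+\tau_i).
\]
This potential also satisfies \eqref{Mbounds}.

Take an integer $\ell\ge C\mu^{-1/2}$ and then a large integer $N$. We verify \textbf{A3} at each $t\in N\ell\Z$, using only the $F_{i,j}$ with $t\le j<t+N\ell$. These sets of indices are disjoint, so we may treat each such $t$ separately. We choose these $F_{i,j}$ independently and uniformly at random.

\subsubsection{The function $G_t$}
For $a=1,\dots,N$, define, from the original potential,
\[
G^a(z)=\max_{\tau\in\R^m}\Big[\M(\tau,z,t)-\tfrac\mu2\big|\tau-(a-\tfrac12)\ell\bar1\big|^2\Big],\qquad G=\frac1N\sum_aG^a .
\]
Since $\M$ is bounded, any maximizer $\tau^a$ has all its components in $[(a-1)\ell+10,\,a\ell-10]$, and
\begin{equation}\label{almost}
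\nabla_\tau\M(\tau^a)=O(\eta^3),\qquad D^2_\tau\M(\tau^a)\le\mu\,\mathrm{Id}.
\end{equation}
The function $G^a$ is Lipschitz. Wherever it is differentiable, $\nabla G^a(z)=\nabla_z\M(\tau^a,z,t)$. Let $G_t$ be the mollification of $G$ at scale $N^{-3}$. Its $C^2$ norm is bounded independently of $t$.

Cover the set of pairs $(z,e)$, with $z\in\I\times\T^d$ and $|e|=1$, by at most $CN^{12d}$ balls of radius $N^{-3}$. For each ball choose a pair $(\bar z,\bar e)$ in the doubled ball such that all the $G^a$ are differentiable at $\bar z$ and
\begin{equation}\label{target}
\langle\nabla G_t(z),e\rangle\le\bar X+1/N\quad\text{on the ball},\qquad\text{where }\bar X=\langle\nabla G(\bar z),\bar e\rangle .
\end{equation}
It suffices to come within $1/N$ of the essential supremum of $\langle\nabla G,e\rangle$ over the doubled ball.

\subsubsection{Creation of critical points}
Fix one ball, and fix maximizers $\tau^a$ at $\bar z$. Put
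\[
X_a=\partial_{\bar e}\M(\tau^a,\bar z,t),\qquad W_a=\sum_i|\bar e(\tau^a_i)|,\qquad W=\max_{[0,N\ell]}|\bar e(\cdot)|\ge1 .
\]
The mean of the $X_a$ is $\bar X$, and $|X_a|\le CW_a\le CW$ by \eqref{Mbounds}. Since $\bar e(\sigma)$ is affine, $|\bar e(\sigma)|\ge W/2$ on a quarter of $[0,N\ell]$. So the mean of the $W_a$ is at least $W/16$. It follows that at least $c\eta N$ indices $a$ satisfy
\begin{equation}\label{useful}
X_a+\tfrac\eta2W_a\ge\bar X+\eta/64 .
\end{equation}

For such an $a$, put $j_i=\lfloor t+\tau_i^a\rfloor$. Consider the event that, for every $i\le m$:
\begin{itemize}
\item $F_{i,j}=0$ for $0<|j-j_i|\le2$;
\item $F_{i,j_i}$ is $\mu$-close to the function \eqref{local} with base point $R^{\tau_i^a}\bar z$, with $\bar s=t+\tau_i^a-j_i$, and with $e'=\bar e(\tau_i^a)/|\bar e(\tau_i^a)|$.
\end{itemize}
This event has probability at least $p_0=(\#\mathcal F)^{-5m}$. The events for different $a$ are independent.

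On this event, at the point $\bar z$ and for $|\tau-\tau^a|\le1/2$,
\[
\M'=\M-\tfrac\eta2|\tau-\tau^a|^2+O_{C^3}(\mu),\qquad
\partial_{\bar e}\M'=\partial_{\bar e}\M+(\eta+O(\mu))W_a .
\]
By \eqref{almost}, $\M'$ has a critical point within $O(\eta^2)$ of $\tau^a$, with Hessian at most $-\frac\eta2\mathrm{Id}$. At this point, \eqref{Mbounds} and \eqref{useful} give
\[
\partial_{\bar e}\M'\ge X_a+\eta W_a-C\eta^2W_a\ge\bar X+\eta/64 .
\]

Now replace $(\bar z,\bar e)$ by any $(z,e)$ in the ball. By \eqref{Mbounds}, the critical point and its Hessian change by $O(N^{-2})$, and $\partial_e\M'$ changes by $O(N^{-1})$. The constants here depend on $\eta$ but not on $N$. With \eqref{target}, this gives $\partial_e\M'-\langle\nabla G_t(z),e\rangle\ge\eta/100$ for large $N$.

The probability that, for some ball, none of the events occurs is at most
\[
CN^{12d}(1-p_0)^{c\eta N}.
\]
This is less than $1$ for large $N$. So a suitable choice exists for each $t\in N\ell\Z$, with constants independent of $t$. Hence \textbf{A3} holds. \qed

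\subsection{Proof of Theorem \ref{gen2}}

Put $\vartheta=(\vphi,\nu t)\in\T^{d+b}$ and $\Omega(I)=(\omega(I),\nu)$. Since $m=1$, \eqref{cov} gives
\[
\M(\tau,z,t)=F(I,\vartheta+\tau\Omega(I)),
\]
where $F\in C^4$ depends linearly and continuously on $\hat h$. We regard $\R^d$ as the space of $\vphi$-directions in $\R^{d+b}$. For a given $I$, call $\vartheta$ \emph{regular} if $\partial_\Omega F=0$ and $\partial_\Omega^2F\ne0$ there.

\subsubsection{Good pairs}
A \emph{pair} $(I,\TT)$ consists of $I\in\I$ and a subtorus $\TT\subset\T^{d+b}$ containing the line $\R\Omega(I)$. For $e\in\R^d$, let $\Sigma(\vartheta,e)$ be the supremum of $0$ and of the values of $\partial_eF$ at the regular points of $\vartheta+\TT$. Call the pair \emph{good} if some smooth function $g$ on $\T^{d+b}$ satisfies
\begin{equation}\label{good}
\partial_eg(\vartheta)<\Sigma(\vartheta,e)\qquad\text{for all }\vartheta\text{ and all unit }e\in\R^d .
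\end{equation}

Give the set of subtori the Hausdorff metric. It is compact. Every subtorus close enough to $\TT$ is contained in $\TT$, because $\T^{d+b}/\TT$ has no small subgroups. So the set of pairs is compact, and so is the set of pairs with $\dim\TT\ge d$.

Every line in the direction $\Omega$ that passes near a regular point contains a nearby regular point, and this is stable under small changes of $F$ and $I$. Hence $\Sigma$ is lower semicontinuous in $(\hat h,I,\TT,\vartheta,e)$, and goodness is an open condition on $(\hat h,I,\TT)$.

Let $\TT_I$ be the closure of $\R\Omega(I)$.

\begin{lem}\label{goodA3}
Let $\I_0\subset\I$ be compact. If $(I,\TT_I)$ is good for all $I\in\I_0$, then \textbf{A3} holds on $\I_0$.
\end{lem}

\begin{proof}
For $\TT=\TT_I$, the supremum defining $\Sigma$ can be taken over the orbit $\vartheta+\R\Omega(I)$. It is therefore lower semicontinuous in $(I,\vartheta,e)$, and a function $g$ that works at $I$ works at nearby actions. A partition of unity in $I$ gives a smooth compactly supported $G(I,\vartheta)$ that satisfies \eqref{good} for each $I\in\I_0$. Put $G_t(z)=G(I,\vphi,\nu t)$.

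At a critical point $\tau$, and for a unit vector $e=(e_I,e_\vphi)$,
\[
\partial_e\M=\partial_IF\cdot e_I+\partial_\vphi F\cdot(e_\vphi+\tau D\omega(I)e_I).
\]
If $e_I=0$, then \eqref{good} gives $\partial_e\M>\partial_eG$ at some non-degenerate critical point, or else $0>\partial_eG$.

If $e_I\ne0$, then $e'=D\omega(I)e_I\ne0$. Apply \eqref{good} in the directions $\pm e'$. For one of them the left side is non-negative, so the orbit contains a regular point with $\partial_{e'}F\ne0$. By recurrence, the orbit contains regular points converging to this one, both as $\tau\to+\infty$ and as $\tau\to-\infty$. Thus $\partial_e\M$ is unbounded above on the non-degenerate critical points.

In both cases we have a strict inequality that persists for nearby $(I,\vartheta,e)$. Compactness gives a uniform $\rho$.
\end{proof}

\subsubsection{Two generic conditions}
Fix a subtorus $\TT$ of dimension $s\ge d$. Let $\mathfrak t$ be its tangent space, and let $\nabla_\TT$ be the gradient along it.

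Suppose that $\Omega(I)\in\mathfrak t$ for some $I$. The integer vectors orthogonal to $\mathfrak t$ are then determined by their $\vphi$-components, since $\nu$ is non-resonant. By the twist condition, the actions near $\I$ with $\Omega(I)\in\mathfrak t$ form a manifold of codimension $d+b-s$. So the corresponding points $(I,\vartheta)$ form a manifold of dimension $d+s$. Consider the following conditions on this manifold.

\smallskip
(G1) There is no point at which $\nabla_\TT F=0$, $\nabla_\TT\partial_\Omega F=0$ and $\partial_\Omega^3F=0$.

\smallskip
(G2) There are no $I$, unit vector $e\in\R^d$, distinct points $\vartheta^\pm$ in one coset of $\TT$, and numbers $a^\pm$, such that at each $\vartheta^\pm$, with $w=e+a^\pm\Omega$,
\[
\nabla_\TT F=0,\qquad\nabla_\TT\partial_wF=0,\qquad
\begin{cases}\partial_wF=0&\text{if }e\notin\mathfrak t,\\ \partial_w^3F=0&\text{if }e\in\mathfrak t.\end{cases}
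\]

Condition (G1) involves $2s+1$ equations in $d+s$ unknowns. Each case of (G2) involves $4s+2$ equations in at most $2d+2s+1$ unknowns. Since $s\ge d$, all three systems are overdetermined.

The equations are $C^1$ in the unknowns. As $w\ne0$, they are given by independent linear functionals of the $3$-jets of $F$ at one or two points. By \eqref{inverse}, every smooth $F$ comes from a smooth $\hat h$, and $\mathcal X$ is $C^5$-dense on compact sets. So these functionals are independent on $\mathcal X$.

Hence, near any value of the unknowns, they are independent on a finite-dimensional subspace $\mathcal X_0\subset\mathcal X$. For perturbations in $\hat h+\mathcal X_0$, the solutions form a $C^1$ manifold of dimension less than $\dim\mathcal X_0$. Its projection to $\mathcal X_0$ has measure zero. Cover the manifolds of unknowns by countably many compact neighborhoods of this kind. Each of them excludes a closed nowhere dense subset of $\mathcal X$. So (G1) and (G2) hold, for all $\TT$ of dimension at least $d$, on a residual subset of $\mathcal X$.

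\begin{lem}\label{generic}
If \textup{(G1)} and \textup{(G2)} hold for $\TT$, then every pair $(I,\TT)$ is good.
\end{lem}

\begin{proof}
Let $\vartheta^+$ and $\vartheta^-$ be any maximum and minimum points of $F$ on a coset $\vartheta+\TT$. If $\partial_\Omega^2F$ vanished at one of them, extremality would give all the equations in (G1). So both points are regular. In particular $F$ is not constant on the coset, and $\vartheta^+\ne\vartheta^-$.

We claim that, for unit $e$,
\begin{equation}\label{strict}
\Sigma(\vartheta,e)=0\quad\Longrightarrow\quad\partial_eF(\vartheta^+)+\partial_eF(\vartheta^-)<0 .
\end{equation}
Otherwise both terms, being non-positive, vanish. Then $\vartheta^\pm$ are local maxima of $\partial_eF$ on the hypersurface $\{\partial_\Omega F=0\}$ of the coset. Lagrange multipliers give $a^\pm$ such that $\nabla_\TT\partial_wF=0$, and we also have $\partial_wF=0$. If $e\in\mathfrak t$, then $\partial_w^2F=0$, and extremality gives $\partial_w^3F=0$. This contradicts (G2).

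Put $L(\vartheta)=\max_{\vartheta+\TT}F+\min_{\vartheta+\TT}F$. This function is Lipschitz, and $\partial_eL=\partial_eF(\vartheta^+)+\partial_eF(\vartheta^-)$ almost everywhere. The set $\{\Sigma=0\}$ is compact, and the extremum points depend upper semicontinuously on the coset. By \eqref{strict}, $\partial_eL\le-c$ almost everywhere on a neighborhood of this set.

So a fine mollification $g_0$ of $L$ has $\partial_eg_0<0$ wherever $\Sigma=0$. On the compact set $\{\partial_eg_0\ge0\}$, the function $\Sigma$ has a positive minimum. Therefore a small positive multiple of $g_0$ satisfies \eqref{good}.
\end{proof}

\subsubsection{End of the proof}
Consider the set of $\hat h$ for which all pairs with $\dim\TT\ge d$ are good. It is open by compactness, and it is dense by Lemma~\ref{generic}.

For such an $\hat h$, the pairs that are not good form a compact set, and their tori have dimension less than $d$. So finitely many of these tori, $\TT_1,\dots,\TT_N$, contain all the others. Let $E$ be the set of $I$ such that $\R\Omega(I)\subset\TT_i$ for some $i$. The manifolds that make up $E$ have codimension $d+b-\dim\TT_i\ge b+1$, so $E$ is empty if $d\le b$. For $I\in\I\setminus E$ the pair $(I,\TT_I)$ is good, and Lemma~\ref{goodA3} applies. \qed

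\appendix

\section{Invariant manifolds and the coordinates \eqref{box}}\label{app}

We use the center-stable manifold theorem in its global form \cite{HPS,V}. Let $L$ be a linear map. Let $f\in C^4_b$ have a Lipschitz constant that is small in terms of $L$. For $\dot y=Ly+f(y)$, the points whose unstable component stays bounded in the future form an invariant graph over the center-stable subspace. The derivatives of this graph up to order three are bounded in terms of $L$ and $\|f\|_{C^4}$. The analogous statement holds in the past.

For each pendulum, choose coordinates $(u_i^0,v_i^0)$ near the origin in which the unstable and stable curves are the axes. Treat $z$, $t$ and $\eps$ as center variables, keeping the field $Y$ fixed. Rescale $\vphi$ and $\eps$, cut off in $\eps$, and cut off the nonlinear terms in $(u^0,v^0)$. The hypothesis of the theorem is then satisfied.

We obtain locally invariant graphs $u^0=g^s(v^0,z,t;\eps)$ and $v^0=g^u(u^0,z,t;\eps)$. They are bounded in $C^3$, they are periodic in $\vphi$ by uniqueness, and they vanish for $\eps=0$. These are the local stable and unstable manifolds of the normally hyperbolic manifold considered in \cite{GL}.

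Put $u=u^0-g^s$ and $v=v^0-g^u$. This change of variables is $O(\eps)$-close to the identity in $C^2$. By invariance, $\dot u$ vanishes on $\{u=0\}$ and $\dot v$ vanishes on $\{v=0\}$. Taylor's formula with integral remainder gives \eqref{box}, with coefficients bounded in $C^1$.

\end{document}
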